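\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,mathrsfs}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\sW}{\mathsf W}
\newcommand{\bB}{\mathbf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vep}{\varepsilon}

\title[Compactness at fixed volume]{Compactness at fixed volume for the constant\\ $Q_{2N}$-curvature problem in all dimensions}
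\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Gong, Kim and Wei found the dimensions $2N<n\le n_1(N)$ in which invertibility of the GJMS operator, a positive Green function and positive mass force compactness for the constant $Q_{2N}$-curvature equation.
We show that the same hypotheses give a compactness theorem in every dimension $n>2N$: a set of positive solutions is relatively compact if and only if it has finitely many volumes.
The volumes of all solutions form a well-ordered set.

The order type of this set is finite for $n\le n_1(N)$, at most $\omega^2$ up to a second critical dimension $n_2(N)$, and at most $\omega^\omega$ beyond it.
Both infinite bounds are attained in every dimension of their ranges.
The second critical dimension is $29$ for $N=1,2$, $30$ for $N=3$, and $2N+23$ for $N\ge4$.
It is also the largest dimension in which solutions with a positive lower bound are compact, and this statement needs no mass hypothesis.
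\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns metrics of constant positive $Q_{2N}$-curvature in a conformal class, in the dimensions where they need not form a compact set.
We prove that the volume detects every loss of compactness, and we determine how complicated the set of volumes can be.

Let $(M^n,g)$ be closed, connected and smooth, and let $P=P_{2N,g}$ be the GJMS operator of order $2N<n$. Put
\[
s:=\frac{n-2N}2,\qquad p:=\frac{n+2N}{n-2N}.
\]
For a fixed $\kappa>0$, let $\cS\subset C^\infty(M)$ be the set of positive solutions of
\begin{equation}\label{eq:main}
Pu=\kappa u^p\quad\text{on }M.
\end{equation}
The metric $u^{2/s}g$ has volume $\cV(u):=\int_Mu^{p+1}dv_g$. We write $\Sigma:=\cV(\cS)$.

We use the hypotheses of Gong--Kim--Wei \cite{GKWa}. The first concerns $P$ and its Green function $G$:
\begin{equation}\label{eq:G}
\ker P=0\quad\text{and}\quad G(x,y)>0\text{ for }x\ne y.\tag{G}
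\end{equation}
Let $\cZ$ be the set where the Weyl tensor and its derivatives of order at most $s-2$ vanish, with $\cZ=M$ if $s<2$.
At $\xi\in\cZ$, the mass $m_g(\xi)$ is the constant term in the spherical mean of the Green function in conformal normal coordinates. The second hypothesis is
\begin{equation}\label{eq:M}
m_g(\xi)>0\quad\text{for all }\xi\in\cZ.\tag{M}
\end{equation}
By \cite[Theorem 1.1]{GKWa}, \eqref{eq:G} and \eqref{eq:M} imply that $\cS$ is compact when $n\le n_1(N)$, where
\[
\begin{array}{c|cccccc}
N&1&2,3&4,5&6,7,8&9,\dots,17&\ge18\\\hline
n_1(N)&24&2N+20&2N+19&2N+18&2N+17&2N+16
\end{array}
\]
In every larger dimension there are counterexamples \cite{Br08,BM,WZ,GKW25,GKWb}.

\medskip
\noindent\textbf{Main results.}
Our first theorem has no restriction on the dimension and no further hypothesis on the metric.

\begin{theorem}\label{thm:1}
Let $N\ge1$ and $n>2N$, and assume \eqref{eq:G} and \eqref{eq:M}.
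\begin{enumerate}
\item[(a)] A subset of $\cS$ is relatively compact in $\cS$ if and only if $\cV$ takes finitely many values on it. In particular, the solutions of any given volume form a compact set.
\item[(b)] The set $\Sigma$ is well ordered: it contains no strictly decreasing sequence.
\end{enumerate}
\end{theorem}

In these terms, \cite[Theorem 1.1]{GKWa} says that $\Sigma$ is finite for $n\le n_1(N)$.
Above $n_1(N)$ a second threshold appears:
\[
n_2(N):=\begin{cases}29&\text{for }N=1,2,\\30&\text{for }N=3,\\2N+23&\text{for }N\ge4.\end{cases}
\]

\begin{theorem}\label{thm:2}
Let $2N<n\le n_2(N)$ and assume only \eqref{eq:G}. Then $\{u\in\cS:\min u\ge\delta\}$ is compact for every $\delta>0$.
For each $n>n_2(N)$, this fails for some metric satisfying \eqref{eq:G} and \eqref{eq:M}.
\end{theorem}

\begin{theorem}\label{thm:3}
Under \eqref{eq:G} and \eqref{eq:M}, the order type of $\Sigma$ is
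\[
\begin{cases}
\text{finite}&\text{if }n\le n_1(N),\\
\text{at most }\omega^2&\text{if }n_1(N)<n\le n_2(N),\\
\text{at most }\omega^\omega&\text{if }n>n_2(N).
\end{cases}
\]
For every $N\ge1$ and $n>n_1(N)$, the bound is attained by a smooth metric on $\mathbb{RP}^n$ satisfying \eqref{eq:G} and \eqref{eq:M}.
\end{theorem}

For $N=1$, positive Yamabe type gives \eqref{eq:G}, and the positive mass theorem gives \eqref{eq:M} outside the round class \cite[Corollary 5.12]{GKWa}. Rescaling to unit volume yields the following.

\begin{corollary}
Consider a conformal class of positive Yamabe type, other than that of the round sphere, on a closed connected manifold of any dimension $n\ge3$.
Its unit-volume metrics with a given constant scalar curvature form a compact set.
The constants that occur form a well-ordered set. This set is finite for $n\le24$, of type at most $\omega^2$ for $25\le n\le29$, and of type at most $\omega^\omega$ for $n\ge30$. These bounds are sharp.
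\end{corollary}

\noindent\textbf{Method.}
We work with the integral equation and expand $G$ in both variables.
Two quadratic forms in the metric jet result: an energy $\cE$ and its dilation derivative, the Pohozaev form $\cQ$.
Only $\cQ$ loses positivity at $n_1(N)$.
The energy, the mass and all bubble interactions lower the volume. Hence a blowing-up sequence of bounded volume approaches its limiting volume strictly from below, and Theorem \ref{thm:1} follows.

A positive lower bound on $u$ makes the metric terms of degree greater than $s/2$ negligible.
Thus $n_2(N)$ is decided by the sign of $\cQ$ in degrees at most $s/2$.
We express $\cQ$ through one sequence with a first-order recurrence, which reduces this sign to matrices of size at most three.

\medskip
\noindent\textbf{Related results.}
Before \cite{GKWa}, compactness was proved by Khuri--Marques--Schoen \cite{KMS} for $N=1$, by Li--Xiong \cite{LX} and Gong--Kim--Wei \cite{GKW25} at orders four and six, and by Mazumdar--Premoselli \cite{MP} in several cases of arbitrary order.
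We take the Hessian of total curvature and its angular decomposition from \cite{GKWa,GKWb}.
Blow-up analysis through integral equations follows Jin--Li--Xiong \cite{JLX} and \cite{LX}.

Section \ref{sec:volume} uses the strategy of Brendle's work on the Yamabe flow \cite{Br05,Br07}: corrected bubbles, interaction estimates \cite{Ba}, and the \L ojasiewicz--Simon inequality \cite{Si}.
For $N=1$, his estimates implicitly contain a one-sided energy bound of the kind proved there; see \cite{GLW} for a fourth-order flow.
Theorem \ref{thm:3} resembles the J\o rgensen--Thurston theorem that volumes of hyperbolic three-manifolds have order type $\omega^\omega$ \cite{Th}.

The examples use the polynomial perturbations of \cite{Br08,BM}.
For $N=1$, Gong--Li \cite{GL} constructed solutions with unbounded volume.
Also for $N=1$, the change between dimensions $29$ and $30$ appears in the work of Marques \cite{Mq} and Gong--Li--Matos \cite{GLM} on the order of Weyl vanishing.

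\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:prelim} expands the Green function, and Section \ref{sec:forms} determines the signs of the two forms.
Section \ref{sec:local} contains the local estimates.
Sections \ref{sec:volume} and \ref{sec:second} prove the compactness statements and the upper bounds for the order type.
Appendix \ref{app:moments} derives the formula for $\cQ$, and Appendix \ref{app:examples} constructs the examples.

\section{Preliminaries}\label{sec:prelim}
We omit sequence indices and pass to subsequences freely.

\subsection{Bubbles and the linearized equation}
Let $\la x\ra:=(1+|x|^2)^{1/2}$ and $U:=\la x\ra^{-2s}$.
Multiplying $P$ and $u$ by constants, we assume that $\kappa=1$ and that the flat operator $P_0$ satisfies $P_0U=U^p$.
Its Green function $G_0$ is a positive multiple of $|x-y|^{-2s}$.
A kernel and its integral operator have the same symbol. Put
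\[
V:=pU^{p-1},\qquad \cV_0:=\int_{\R^n}U^{p+1},\qquad \mathsf c:=\int_{\R^n}U^p,\qquad [x,y]:=1+|x|+|y|.
\]
Let $Z_0,Z_1,\dots,Z_n$ be the derivatives of $U_{a,\lambda}:=\lambda^{-s}U((\cdot-a)/\lambda)$ in $\lambda,a_1,\dots,a_n$ at $(a,\lambda)=(0,1)$. Then $\int VZ_0=s\mathsf c$.
Splitting the integral at $|y|=2\la x\ra$ gives
\begin{equation}\label{eq:conv}
\int_{\R^n}[x,y]^aG_0(x,y)U^p(y)\,dy\le C\la x\ra^{a-2s}\qquad(0\le a<n).
\end{equation}

Fix $\sigma:=s+\frac14$, so that $\sigma<2s$ and $2\sigma<n$.
Let $X$ be the space of measurable functions with $\|\phi\|:=\sup\la x\ra^{2s-\sigma}|\phi|<\infty$, and let $T\phi:=G_0(V\phi)$.
The operator $T$ gains a positive power of decay and is compact on $X$.
If $R\to\infty$, and $\theta$ is bounded and tends to zero locally uniformly, then
\begin{equation}\label{eq:small}
\|\one_{B_R^c}T\phi\|+\|T(\theta\phi)\|=o(\|\phi\|).
\end{equation}
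Under stereographic projection, $T$ has eigenvalue $p(s)_k/(n-s)_k$ on spherical harmonics of degree $k$, where $(a)_k:=a(a+1)\cdots(a+k-1)$.
Hence $1-T$ has kernel spanned by the $Z_\alpha$ and range $\{f:\int VZ_\alpha f=0\text{ for all }\alpha\}$.
It is an isomorphism onto this range from the subspace
\begin{equation}\label{eq:orth}
\int_{B_1}\phi Z_\alpha=0\qquad(0\le\alpha\le n).
\end{equation}

\subsection{The Green function in two variables}
In a chart with $\det g=1$, the pseudodifferential parametrix of $P$ gives
\begin{equation}\label{eq:param}
G(x,y)=\sum_{j=0}^{2s}k_j(x,x-y)+\Lambda(x)\log\frac1{|x-y|}+A(x,y).
\end{equation}
Here $k_j(x,\cdot)$ is homogeneous of degree $j-2s$, and $k_{2s}(x,\cdot)$ has zero spherical mean.
The function $k_j$ is a universal $O(n)$-equivariant expression, smooth in $g(x)$ and polynomial in its derivatives, with $j$ derivatives in each term.
The same holds for $\Lambda$, with $2s$ derivatives.
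The remainder $A$ lies in $C^{1/2}$ and depends continuously on the smooth metric and the chart.
Under \eqref{eq:G}, it follows that
\begin{equation}\label{eq:pos}
d(x,y)^{2s}G(x,y)\ \text{ extends to a positive continuous function on }M\times M.
\end{equation}

For a trace-free symmetric polynomial tensor $K$, let $G_1[K]$ and $G_2[K]$ be the coefficients of $t$ and $t^2$ in $\sum k_j$ for the metric $\exp(tK)$.
If $\deg K<s$, these kernels are symmetric and are covariant under translations and dilations.

Let $\fJ_d$ be the space of trace-free symmetric polynomial tensors, homogeneous of degree $d$, with $H(x)x=0$.
The value $H(x)$ is a trace-free tensor on $x^\perp$. As a representation of $O(n-1)$, the space of such tensors has no trivial or standard component. Therefore
\begin{equation}\label{eq:sym}
\text{every $O(n)$-equivariant linear map from $\fJ_d$ to $\R$ or $\R^n$ is zero.}
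\end{equation}

Call a chart \emph{normal} if $g=\exp H$ with $\operatorname{tr}H=0$, $H=O(|x|^2)$, and Taylor terms $H_d\in\fJ_d$ for $d\le2s$.
Conformal normal coordinates \cite{LP} at $\xi$ become normal after replacing $x_1$ by $\int_0^{x_1}\sqrt{\det g}$, which changes only jets of high order.
We always transform $u$ and $G$ to the corresponding conformal metric.
As in \cite[Section 2.1]{GKWa}, $\xi\in\cZ$ exactly when $H_d=0$ for $d\le s$.
At such a point no nonlinear term in $H$ has total degree at most $2s$, and the linear terms have zero mean by \eqref{eq:sym}. Thus $m_g(\xi)=A(0,0)$.

We set $H_s:=0$ unless $s$ is an integer at least two, and let $\Lambda_2(H_s)$ be the part of $\Lambda(0)$ quadratic in $H_s$. For $\mu>0$, define
\begin{gather*}
G_\mu(x,y):=\mu^{2s}G(\mu x,\mu y),\qquad K:=\sum_{2\le d<s}\mu^dH_d,\\
J^2:=|K|^2+\mu^{2s}|H_s|^2\log\tfrac1\mu,\qquad
\fm:=\mu^{2s}\bigl(\Lambda_2(H_s)\log\tfrac1\mu+A(0,0)\bigr),
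\end{gather*}
where $|\cdot|$ is a norm on coefficients.

\begin{lemma}\label{lem:kernel}
Let $\mu\to0$ in a bounded family of normal charts of radius $r_0$, and let $J+\mu^s=O(\Theta)$. For $|x|,|y|\le r_0/\mu$,
\begin{align}
G_\mu&=G_0+O\bigl((\mu[x,y])^{1/2}\bigr)G_0,\label{eq:k0}\\
G_\mu&=G_0+G_1[K]+o(\Theta)[x,y]^\sigma G_0,\label{eq:k1}\\
G_\mu&=G_0+\sum_{d\le2s}\mu^dG_1[H_d]+G_2[K]+\fm+o(\Theta^2)[x,y]^{2\sigma}G_0.\label{eq:k2}
\end{align}
\end{lemma}
\begin{proof}
Apply Taylor's formula to \eqref{eq:param}.
Up to $O((\mu[x,y])^{2\sigma})G_0$, the difference $G_\mu-G_0$ consists of $\mu^{2s}(A(0,0)-\Lambda(0)\log(\mu|x-y|))$ and finitely many monomials in the $\mu^dH_d$.
A monomial of total degree $D\le2s$ is bounded by $C\prod_i|\mu^{d_i}H_{d_i}|\,[x,y]^DG_0$. This gives \eqref{eq:k0}.
The constant, the logarithm and the monomials with $D>s$ are $O((\mu[x,y])^\sigma)G_0$. Since $\mu^s|H_s|=o(J)$, we obtain \eqref{eq:k1}.

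Every factor $\mu^dH_d$ with $d\ge s$ is $o(\Theta)$. So each nonlinear monomial outside $G_2[K]$ has coefficient $o(\Theta^2)$.
By \eqref{eq:sym}, $\Lambda(0)$ has no linear term. Each monomial of $\Lambda(0)-\Lambda_2(H_s)$ therefore contains some $H_d$ with $d<s$, and $\mu^{2s}|H_d|\log\frac1\mu=o(J\mu^s)$.
Finally, $\mu^{2s}\Lambda(0)=o(\Theta^2)$ accounts for the term with $\log|x-y|$.
\end{proof}

\section{The energy form and the Pohozaev form}\label{sec:forms}
\subsection{Positivity of the energy in all dimensions}
Let $K$ be a trace-free polynomial tensor of degree less than $s$, and write $P_{\exp(tK)}=P_0+tP_1+t^2P_2+\cdots$.
The functions $u_k:=G_k[K]U^p$ decay at infinity and satisfy
\begin{equation}\label{eq:uk}
P_0u_1=-P_1U,\qquad P_0u_2=-P_1u_1-P_2U.
\end{equation}
By \cite[Proposition 3.5]{GKWa}, the equation $(P_0-V)\Psi=-P_1U$ is solvable, so
\begin{equation}\label{eq:solv}
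\int VZ_\alpha\,G_1[K]U^p=0.
\end{equation}
Let $\Psi=\Psi[K]$ solve $(1-T)\Psi=G_1[K]U^p$ with the normalization \eqref{eq:orth}.
If $H_d\in\fJ_d$, then $\Psi[H_d]=O(\la x\ra^{d-2s})$ by \eqref{eq:conv}, and its spherical means vanish by \eqref{eq:sym}. Define
\[
\cE(K):=\la U^p,G_2[K]U^p\ra+\la V\Psi,G_1[K]U^p\ra.
\]

\begin{lemma}\label{lem:E}
The form $\cE$ is positive definite on $\bigoplus_{2\le d<s}\fJ_d$, and it is unchanged when a tensor of degree at most one is added to $K$.
If $s\ge2$ is an integer, then $\Lambda_2$ is positive definite on $\fJ_s$.
\end{lemma}
\begin{proof}
Integration by parts in \eqref{eq:uk} gives $\cE(K)=-\la U,P_2U+P_1\Psi\ra$.
Let $\Pi h$ be the transverse-traceless part of the tensor on $\mathbb S^n$ corresponding to $K$.
By \cite[Proposition 3.6]{GKWa}, $\cE(K)$ is a negative multiple of the Hessian of normalized total $Q_{2N}$-curvature at $\Pi h$.
This Hessian is negative definite, and $K\mapsto\Pi h$ is injective on $\bigoplus\fJ_d$ \cite[Propositions 3.1 and 3.8]{GKWa}.
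Tensors of degree at most one are Lie derivatives of the flat metric and have $\Pi h=0$.

For $K=H_s$, we use the kernel form of the second equation in \eqref{eq:uk}, with $G_2$ replaced by $G_2-\Lambda_2\log|x-y|$.
Set $y=0$ and average over the unit sphere.
Since $P_0\log(1/|x|)$ is a positive multiple of $|x|^{-2N}$, we find that $\Lambda_2(H_s)$ is a positive multiple of the mean of $-(P_2G_0+P_1G_1)(\cdot,0)$.
At infinity, $U$ and $\Psi$ are asymptotic to $\mathsf cG_0(\cdot,0)$ and $\mathsf cG_1(\cdot,0)$ \cite[Lemma 7.2]{GKWa}.
Thus $\Lambda_2(H_s)$ is a positive multiple of the coefficient of $\log R$ in $-\int_{B_R}U(P_2U+P_1\Psi)$.
This integral differs by $O(1)$ from the energy of $H_s$ cut off at radius $R$ \cite[proof of Lemma 6.7]{GKWa}.
The logarithmic coefficient of that energy is positive definite \cite[Proposition 5.3 and Lemma 5.4]{GKWa}.
None of the cited facts restricts the dimension from above.
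\end{proof}

The number $\cE(K)$ is the stationary value, attained at $f=V\Psi$, of
\[
\la U^p,G_2U^p\ra+2\la f,G_1U^p\ra+\la f,G_0f\ra-\int f^2/V.
\]
Replacing $U$ by $U_{a,\lambda}$ gives $\cE_K(a,\lambda):=\cE(K(a+\lambda\,\cdot))$. Differentiation at $(0,1)$ yields
\begin{equation}\label{eq:Phi}
\Phi_\alpha(K):=\tfrac12\partial_\alpha\cE_K(0,1)
=\la VZ_\alpha,G_2U^p+G_1(V\Psi)\ra+\frac{p(p-1)}2\int U^{p-2}Z_\alpha\Psi^2.
\end{equation}
The \emph{Pohozaev form} is $\cQ:=\Phi_0$. On $\fJ_d$ it equals $d\,\cE$.

\subsection{A closed formula for the Pohozaev form}
Put $v:=n/2$. For integers $0\le m<s$, with $t:=v-m$, define $a_m>0$ by
\begin{equation}\label{eq:rec}
(2m+1)(t^2-N^2)a_m=mt(2t+1)a_{m-1}+1.
\end{equation}
Set $\nu_m:=m!^2\,\Gamma(v-m)a_m$, and define a linear functional on even polynomials by
\[
\cL(\pi_m):=\Gamma(v+m)\nu_m,\qquad \pi_m(y):=\prod_{r=0}^{m-1}\bigl(y^2-(v+r)^2\bigr).
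\]
We write $f_\pm(y):=f(y\pm\frac12)$ and
\[
\beta_T:=1,\qquad\beta_V:=y^2-(v-1)^2,\qquad\beta_S:=\beta_V\cdot\bigl(y^2-(v-2)^2\bigr).
\]
By \cite[Section 3.3]{GKWa}, $\bigoplus\fJ_d$ splits into $\cQ$-orthogonal blocks of tensor, vector and scalar type $\varsigma=T,V,S$ and angular degree $\ell\ge2$.
The $j$th element of a block has degree $\ell+2j$, $\ell+1+2j$ or $\ell+2+2j$, respectively.
In type $T$ it is $|x|^{2j}\sM$, where $\sM\in\fJ_\ell$ is harmonic and divergence free.

\begin{proposition}\label{prop:formula}
On each block there is a linear map $K\mapsto f$, sending the $j$th element to an even polynomial of degree exactly $2j$, such that
\[
\cQ(K)=c\,\cL(\beta_\varsigma\pi_\ell f_-f_+),\qquad c>0.
\]
In type $T$ with $\|\sM\|_{L^2(\mathbb S^{n-1})}=1$, the constant $c$ is independent of $\ell$, and the polynomial of $|x|^{2j}\sM$ has leading coefficient $\Gamma(v-j)/\Gamma(\ell+j)$.
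\end{proposition}

The proof is in Appendix \ref{app:moments}.
Both $\beta_S$ and $\pi_{\ell+2}/\pi_\ell$ have the form $g_-g_+$ with $g$ even and quadratic.
Also $\beta_V\pi_\ell=\pi_{\ell+1}+((v+\ell)^2-(v-1)^2)\pi_\ell$.
Therefore \emph{$\cQ$ is positive definite up to a given degree as soon as the two tensor blocks $\ell=2,3$ are.}

Let $b:=v+\ell$, $g_j:=\prod_{r<j}(y^2-(b+2r+\frac12)^2)$, and $\{f,g\}:=\frac12\pi_\ell(f_-g_++f_+g_-)$. Direct expansion gives
\begin{gather*}
\{g_j,g_j\}=\pi_{\ell+2j},\qquad \{g_j,g_{j+1}\}=\pi_{\ell+2j+1}-(b+2j)\pi_{\ell+2j},\\
\{g_0,g_2\}=\pi_{\ell+2}-4(b+1)\pi_{\ell+1}+6b(b+1)\pi_\ell.
\end{gather*}
Put $\rho_m:=\nu_m/\nu_{m-1}$. In the basis $g_j/(b)_j$, the block $\ell=2$ with degrees $2,4,6$ is a positive multiple of the symmetric matrix
\[
\sA=\begin{pmatrix}
1&\rho_3-1&\rho_3\rho_4-4\rho_3+6\\[2pt]
*&\frac{b+1}b\rho_3\rho_4&\frac{b+2}b\rho_3\rho_4(\rho_5-1)\\[2pt]
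*&*&\frac{(b+2)(b+3)}{b(b+1)}\rho_3\rho_4\rho_5\rho_6
\end{pmatrix}.
\]
For $\ell=3$, each $\rho_m$ is replaced by $\rho_{m+1}$.

For fixed $v$, the solution of \eqref{eq:rec} increases with $N$. At $N=1$ it is $a_m=1/((v+1)(t-1))$.
Hence $0<1/a_{m-1}\le(v+1)t$, and \eqref{eq:rec} gives
\begin{equation}\label{eq:rho}
\frac{m^3}{(2m+1)(s-m)}\le\rho_m\le\bar\rho_m:=\frac{m^2(t+1)}{t^2-N^2}\le\frac{m^2}{s-m}.
\end{equation}

\subsection{The second critical dimension}
\begin{proposition}\label{prop:plus}
If $n\le n_2(N)$, then $\cQ$ is positive definite on $\bigoplus_{2\le d\le s/2}\fJ_d$.
\end{proposition}
\begin{proof}
Here $s\le27/2$, so $d\le6$. Blocks of size one are positive.
A block of size two is positive if $\rho_{\ell+1}\rho_{\ell+2}>(\rho_{\ell+1}-1)^2$.
For $\ell=3$ it occurs when $s\ge10$, and then \eqref{eq:rho} gives $\frac23\le\rho_4\le\frac83$ and $\rho_5\ge\frac43$.
For $\ell=2$ and $8\le s<12$, it gives $\frac37\le\rho_3\le\frac95$ and $\rho_4\ge\frac89$.
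The inequality follows in both cases.

Seven pairs have $s\ge12$. For them \eqref{eq:rec} gives the following rational numbers, shown rounded.
\[
\begin{array}{cccccc}\toprule
(N,n)&\rho_3&\rho_4&\rho_5&\rho_6&\det\sA/\prod_j\sA_{jj}\\\midrule
(1,26)&1&2&3.5714&6&0.416\\
(1,27)&0.9474&1.8824&3.3333&5.5385&0.312\\
(1,28)&0.9&1.7778&3.125&5.1429&0.177\\
(1,29)&0.8571&1.6842&2.9412&4.8&0.0079\\
(2,28)&0.9162&1.8170&3.2117&5.328&0.235\\
(2,29)&0.8712&1.7177&3.0138&4.9512&0.076\\
(3,30)&0.8522&1.6810&2.9529&4.8634&0.0036\\\bottomrule
\end{array}
\]
In every row the second leading minor is also positive.
\end{proof}

Write $x=(x',x_n)$. Let $\sW_{ij}(x):=W_{ikjl}x^kx^l$, where $W\ne0$ is an algebraic Weyl tensor on $\R^{n-1}$.
For real $\tau\in(4,s)$, let $E_\tau$ be the space of polynomial tensors $f(|x'|^2,x_n^2)\sW$ of degree at most $\tau$ whose part of degree $\tau$, if any, is independent of $x_n$.

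\begin{proposition}\label{prop:minus}
If $n>n_2(N)$, then $\cQ$ takes a negative value on $E_{s/2}$.
\end{proposition}
\begin{proof}
Here $s\ge12$. Multiply the last diagonal entry of $\sA$ by $\vartheta\ge1$. The value of the resulting form at $(-\frac92,-\frac52,1)$ is
\[
q=-\frac{225}4+\rho_3\left\{\frac{117}2+\rho_4\left[\frac94+\frac{65}{4b}+\rho_5\left(\vartheta\frac{(b+2)(b+3)}{b(b+1)}\rho_6-5-\frac{10}b\right)\right]\right\}.
\]
In each case below, $q$ increases as we replace $\rho_6,b,\rho_5,\rho_4,\rho_3$, in this order, by the stated bounds.
Note that $\bar\rho_m$ decreases in $n$ for fixed $N$, and in $N$ for fixed $s$.

Suppose $s>12$. Comparison with $(N,n)=(1,30),(2,30),(3,31)$ gives $b\ge17$ and
$(\rho_3,\dots,\rho_6)\le(0.836,1.642,2.865,4.68)$ componentwise.
For $\vartheta=1$ we obtain $q<-2$. The three elements of this block lie in $E_{s/2}$.

Suppose $s=12$, so that $N\ge4$. Then $b\ge18$ and $(\rho_3,\dots,\rho_6)\le(\frac{14}{17},\frac{13}8,\frac{20}7,\frac{33}7)$.
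For $\vartheta=1.13$ we obtain $q<-0.08$.
In degree six, only the multiples of
\[
|x'|^4\sW=|x|^4\sM_2+|x|^2\sM_4+\sM_6
\]
are now available. The harmonic tensors $\sM_\ell$ come from the Gegenbauer expansion of $(1-\zeta^2)^2$, where $\zeta=x_n/|x|$, for the weight $(1-\zeta^2)^{b-3/2}$.
Normalize $\sW$ in $L^2(\mathbb S^{n-1})$. Beta integrals and the norm of the monic quartic Gegenbauer polynomial give $\|\sM_2\|_2=(b-\frac12)_2/(b)_2>0.94$ and
\[
\frac{\|\sM_4\|_2^2+\|\sM_6\|_2^2}{\|\sM_2\|_2^2}=\frac{2b^2+5b+\frac32}{(b+2)(b+3)(b^2-\frac14)}<\frac2{b^2},\qquad
\|\sM_6\|_2^2\le\frac{24}{(2b)^4}.
\]
Since $\sM_4\in E_6$, we may add a multiple of it to make the polynomial in the block $\ell=4$ proportional to $g_1$.
The blocks $\ell=4,6$ then contribute multiples of $\cL(\pi_6)$.
By Proposition \ref{prop:formula}, their effect is to multiply the last entry of $\sA$ by
\[
1+\frac{(v-2)^2}{16}\frac{\|\sM_4\|_2^2}{\|\sM_2\|_2^2}+\frac{(v-1)^2(v-2)^2}{400}\frac{\|\sM_6\|_2^2}{\|\sM_2\|_2^2}<1.13.
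\]
The coefficients of $\sW$ and $|x|^2\sW$ are free, so $\cQ$ takes a negative value.
\end{proof}

\section{Local corrections and the reduced equation}\label{sec:local}
\subsection{The energy of a corrected bubble}
On $H^N(M)$, let
\[
I(u):=\frac12\la u,Pu\ra-\frac1{p+1}\int_Mu_+^{p+1}.
\]
Solutions satisfy $I=\frac Nn\cV$. Put $q:=(p+1)/p$, so that $L^q\subset H^{-N}$, and let $\bB_{\xi,\mu}:=\mu^s(\mu+d(\xi,\cdot))^{-2s}$.
Fix a small $r_0>0$. In the normal chart at $\xi$, rescaled by $\mu$, set
\[
F:=(U^p+V\Psi[K])\one_{B_R},\qquad R:=r_0/\mu.
\]
The \emph{corrected bubble} $W=W_{\xi,\mu}$ is the solution of $PW=F$, transformed back to $(M,g)$.

\begin{lemma}\label{lem:bubble}
Assume \eqref{eq:G} and \eqref{eq:M}. Let $\mu\to0$ and $\Theta:=J+\mu^s$. Then $W\asymp\bB_{\xi,\mu}$ and
\begin{gather}
|PW-W^p|\le C(\mu+d(\xi,\cdot))^{1/2}\bB_{\xi,\mu}^p,\qquad \|PW-W^p\|_{L^q}=o(\Theta),\label{eq:err}\\
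I(W)\le\tfrac Nn\cV_0-c\,\Theta^2.\label{eq:one}
\end{gather}
\end{lemma}
\begin{proof}
We use the rescaled variables. On $B_R$ we have $|\Psi|\le C(\mu\la x\ra)^2U$, so $F\asymp U^p$.
The pointwise assertions follow from \eqref{eq:pos}, \eqref{eq:k0} and \eqref{eq:conv}.
Outside $B_R$, $\int W^{p+1}=O(\mu^n)$, which is negligible in both remaining estimates.
Inside, \eqref{eq:k1} and \eqref{eq:small} give
\[
W=U+T\Psi+G_1[K]U^p+o(\Theta)\la x\ra^{\sigma-2s}=U+\Psi+o(\Theta)\la x\ra^{\sigma-2s}.
\]
We have $V\la x\ra^{\sigma-2s}\in L^q$ and $V\la x\ra^{2\sigma-4s}\in L^1$.
Dominated convergence proves the second part of \eqref{eq:err}, and also
\[
\int FW-\frac1{p+1}\int W^{p+1}=\frac p{p+1}\cV_0+\frac12\int V\Psi^2+o(\Theta^2).
\]
In $\la F,G_\mu F\ra$ the linear terms vanish by \eqref{eq:sym}. By \eqref{eq:k1}, \eqref{eq:k2} and the equation for $\Psi$,
\[
\la F,G_\mu F\ra=\cV_0+\int V\Psi^2+\cE(K)+\mathsf c^2\fm+o(\Theta^2).
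\]
Subtracting half of this from the previous identity gives
\[
I(W)=\tfrac Nn\cV_0-\tfrac12\bigl(\cE(K)+\mathsf c^2\fm\bigr)+o(\Theta^2).
\]
By Lemma \ref{lem:E}, the bracket is at least $cJ^2+\mathsf c^2\mu^{2s}A(0,0)$.
If $\xi$ converges to a point of $\cZ$, then $A(0,0)\ge c$ by \eqref{eq:M}. Otherwise $\mu^s=o(J)$.
In both cases \eqref{eq:one} follows.
\end{proof}

\subsection{Projection onto the Jacobi fields}
The next lemma is used both for Theorem \ref{thm:2} and for the examples.

\begin{lemma}\label{lem:red}
Let $R\to\infty$ and $\Theta\to0$. Let $K$ be trace-free of degree less than $s$, with $R^{-s}+|K|=O(\Theta)$.
Let $\cG$ be a kernel on $B_R\times B_R$ with the expansion \eqref{eq:k1}.
Let $\phi\in X$ tend to zero locally uniformly. Fix $L\ge2$ and put
\[
w:=\min\{(U+\phi)_+,LU\},\qquad
\cF:=\one_{B_R}\bigl(\cG(w^p\one_{B_R})-U-T\phi\bigr).
\]
\begin{enumerate}
\item[(a)] We have $\|\cF-G_1[K]U^p\|=o(\Theta+\|\phi\|)$.
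\item[(b)] If $\|\phi-\Psi[K]\|=o(\Theta)$, then
\[
\int VZ_\alpha\cF=\Phi_\alpha(K)+\iint_{B_R\times B_R}(VZ_\alpha)(x)\,(\cG-G_0-G_2[K])(x,y)\,U^p(y)+o(\Theta^2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal N:=(w^p-U^p-V\phi)\one_{B_R}$, so that $|\mathcal N|\le C\min\{V|\phi|,U^{p-2}\phi^2\}$. On $B_R$,
\[
\cF=G_0\mathcal N+(\cG-G_0)(w^p\one_{B_R})-G_0\bigl((U^p+V\phi)\one_{B_R^c}\bigr).
\]
By \eqref{eq:small} and $G_0(U^p\one_{B_R^c})=O(R^{-n})$, the first and third terms have norm $o(\Theta+\|\phi\|)$ on $B_R$.
The second is $G_1[K]U^p+o(\Theta)$ by \eqref{eq:conv}, because $\deg K<\sigma$ and $w\to U$ locally. For the same reason $\|\one_{B_R^c}G_1[K]U^p\|=o(\Theta)$. This proves (a).

For (b), use $G_0(VZ_\alpha)=Z_\alpha$.
The tails in the first and third terms contribute $O(R^{-n}+\Theta R^{\sigma-n})=o(\Theta^2)$.
Both $Z_\alpha\mathcal N$ and $(w^p-U^p)(y)\int VZ_\alpha(\cG-G_0)(\cdot,y)$ are bounded by the integrable function $C\Theta^2\la y\ra^{2\sigma-2n}$.
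By dominated convergence, their integrals give the two terms of \eqref{eq:Phi} that contain $\Psi$.
What remains is the pairing of $VZ_\alpha$ with $(\cG-G_0)U^p$ on $B_R$.
\end{proof}

\section{Proof of the compactness theorem in all dimensions}\label{sec:volume}
We begin with two standard consequences of $u=Gu^p$.
First, $\max u\ge c$ and $\min u\ge c\int u^p$ on $\cS$. With elliptic estimates, this makes uniformly bounded subsets of $\cS$ relatively compact in $\cS$.

Second, if $\max u\to\infty$, the rescalings at a maximum point converge locally uniformly to $U$.
Indeed, \eqref{eq:pos} makes them equicontinuous, and a limit satisfies $w=G_0w^p+c$ with $c\ge0$.
Finiteness of $G_0w^p$ forces $c=0$, and the classification in \cite{CLO} applies.

Now let $u_i\in\cS$ have bounded volume. Since $P$ is invertible, the sequence is bounded in $H^N$.
The Struwe decomposition \cite{Ma}, with the orthogonality of profiles \cite{Ge}, states the following.
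Along a subsequence, $u_i$ equals its weak limit $u_\infty$ plus $k\ge0$ standard bubbles, up to $o(1)$ in $H^N$.
Their centers $\xi_j$ and scales $\mu_j\to0$ satisfy
\[
\vep_{jl}:=\Bigl(\frac{\mu_j}{\mu_l}+\frac{\mu_l}{\mu_j}+\frac{d(\xi_j,\xi_l)^2}{\mu_j\mu_l}\Bigr)^{-s}\to0\qquad(j\ne l),
\]
and $\cV(u_i)\to\cV(u_\infty)+k\cV_0$.
Here $u_\infty\in\cS\cup\{0\}$. By the preceding remarks, $k=0$ exactly when the subsequence is uniformly bounded.

\begin{proposition}\label{prop:deficit}
Assume \eqref{eq:G} and \eqref{eq:M}. For all large $i$,
\[
\cV(u_i)=\cV(u_\infty)\ \text{ if }k=0,\qquad \cV(u_i)<\cV(u_\infty)+k\cV_0\ \text{ if }k\ge1.
\]
\end{proposition}
\begin{proof}
\emph{Step 1. The weak limit.}
Let $\mathcal K:=\ker(P-pu_\infty^{p-1})$.
If $u_\infty>0$, the analytic implicit function theorem gives, for small $z\in\mathcal K$, a unique nearby $u_z\in u_\infty+z+\mathcal K^\perp$ with
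\[
\zeta:=Pu_z-u_z^p\in\mathcal K.
\]
The function $z\mapsto I(u_z)$ is analytic and has gradient $\zeta$. By the \L ojasiewicz inequality, for some $\theta>0$,
\begin{equation}\label{eq:Loj}
|I(u_z)-I(u_\infty)|\le C|\zeta|^{1+\theta}.
\end{equation}
If $k=0$, then $u_i=u_z$ with $\zeta=0$, which proves the first assertion.

Let $k\ge1$. Put $W_j:=W_{\xi_j,\mu_j}$ for $j\ge1$. If $u_\infty>0$, add $W_0:=u_z$, regarded as a bubble of scale $\mu_0=1$.
If $u_\infty=0$, omit this index; then $\mathcal K=0$ and $\zeta=0$.
Write $W:=\sum W_j$ and $\phi:=u_i-W$.

We adjust the parameters so that $\phi\perp\mathcal K$ and the rescaling of $\phi$ at each $(\xi_j,\mu_j)$, $j\ge1$, satisfies \eqref{eq:orth}.
As functions of $z$ and of the rescaled parameters, these pairings converge uniformly to a product of maps with nondegenerate zeros.
Brouwer degree therefore provides the adjustment, with $\phi\to0$ in $H^N$. Set
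\[
e:=\sum_{j\ne l}\int W_j^pW_l,\qquad \Delta:=e+\sum_{j\ge1}\Theta_j^2,
\]
with $\Theta_j$ as in Lemma \ref{lem:bubble}.

\emph{Step 2. Interactions.}
For $0<\tau<(p+1)/2$, the standard estimates \cite{Ba} give $\int W_j^{p+1-\tau}W_l^\tau\asymp\vep_{jl}^\tau$. In particular, $e\asymp\sum\vep_{jl}$.
We claim that
\begin{equation}\label{eq:cross}
\la PW_j,W_l\ra=\int W_j^pW_l+o(\vep_{jl}).
\end{equation}
For $j=0$ this follows from $\zeta\to0$.
For $j\ge1$, use \eqref{eq:err}. The ball of radius $r$ about $\xi_j$ contributes $O(r^{1/2}\vep_{jl})$ to the error. Its complement contributes $O_r(\mu_j^{ps}\mu_l^s)=o(\vep_{jl})$. Letting $r\to0$ proves the claim.

Where $W_j$ is the largest summand, $W^{p+1}\ge W_j^{p+1}+(p+1)W_j^p\sum_{l\ne j}W_l$. Hence
\[
\int W^{p+1}\ge\sum_j\int W_j^{p+1}+(p+1)e-C\sum_{j\ne l}\int\min(W_j,W_l)^{p+1}.
\]
Similarly, $|W^p-\sum W_j^p|\le C\sum_{j\ne l}\max(W_j,W_l)^{p-1}\min(W_j,W_l)$.
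Choose $1<\tau<\min\{q,(p+1)/2\}$.
Then both the last sum of integrals and $\int|W^p-\sum W_j^p|^q$ are $O(e^\tau)$.
Since $q<2$, Lemma \ref{lem:bubble} and \eqref{eq:cross} yield
\begin{equation}\label{eq:multi}
I(W)\le\sum_jI(W_j)-\bigl(\tfrac12-o(1)\bigr)e,\qquad \|PW-W^p-\zeta\|_{L^q}^2=o(\Delta).
\end{equation}

\emph{Step 3. The remainder.}
Let $\mathscr L:=P-pW^{p-1}$. For all $\varphi$ satisfying our orthogonality conditions and all $\eta\in\mathcal K$,
\begin{equation}\label{eq:lin}
\|\varphi\|_{H^N}+|\eta|\le C\|\mathscr L\varphi+\eta\|_{H^{-N}}.
\end{equation}
Otherwise, normalize the left side to one and let the right side tend to zero.
The weak limits satisfy $(P-pu_\infty^{p-1})\varphi_\infty=-\eta_\infty$, so both vanish.
At each bubble, the rescaled weak limit lies in the span of the $Z_\alpha$ and vanishes by \eqref{eq:orth}.
Thus $W^{p-1}\varphi\to0$ in $L^q$, and $P\varphi\to0$ in $H^{-N}$. This contradicts the invertibility of $P$.

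The equation for $u_i$, together with \eqref{eq:multi} and \eqref{eq:lin}, gives $\|\phi\|_{H^N}^2=o(\Delta)$.
Because $I'(u_i)=0$, we conclude that $I(u_i)=I(W)+o(\Delta)$.

\emph{Step 4. The energy of $W_0$.}
Suppose $u_\infty>0$. Let $\psi$ be the derivative of $u_z$ in a unit direction of $\mathcal K$ for which $\la\zeta,\psi\ra=|\zeta|$.
Then $\psi':=(P-pW_0^{p-1})\psi\in\mathcal K$. Testing the equation with $\psi$ gives
\[
|\zeta|=-\la\psi',u_i-W_0\ra+\int\bigl(u_i^p-W_0^p-pW_0^{p-1}(u_i-W_0)\bigr)\psi.
\]
We have $\la\psi',\phi\ra=0$, and the last integrand is at most $C\sum_{j\ge1}(W_j+W_j^p)+C(\phi^2+|\phi|^{p+1})$ in absolute value.
Since $\mu_j^s\asymp\vep_{j0}$,
\[
|\zeta|\le C\sum_{j\ge1}\mu_j^s+C\|\phi\|_{H^N}^2\le C\Delta.
\]
By \eqref{eq:Loj}, $I(W_0)=I(u_\infty)+o(\Delta)$.

Combining the four steps with \eqref{eq:one} gives $I(u_i)\le I(u_\infty)+k\frac Nn\cV_0-c\Delta$.
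\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Along a sequence whose volumes are constant or decreasing, Proposition \ref{prop:deficit} excludes $k\ge1$.
A subsequence therefore converges in $\cS$, and its volumes are eventually constant.
This proves (b) and the compactness of each level set of $\cV$.
The case $k=0$ also shows that $\cV$ is locally constant on $\cS$. It thus takes finitely many values on each compact subset.
\end{proof}

\section{Solutions with a lower bound and order types}\label{sec:second}
\begin{proof}[Proof of compactness in Theorem \ref{thm:2}]
Suppose that $\min u\ge\delta$ and $\max u\to\infty$. We analyze only the highest bubble.
By Brouwer degree, we choose a center near a maximum point and a scale $\mu$ such that the rescaled solution $w$ converges locally to $U$ and $w-U$ satisfies \eqref{eq:orth}.
Then $c\mu^s\le w\le C$ on the whole rescaled manifold.

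Fix a large $L$, and let $R$ be the largest radius such that $w\le LU$ on $B_R$.
Then $R\to\infty$ and
\begin{equation}\label{eq:R}
\mu^s\le CR^{-2s}.
\end{equation}
Put $\eta:=G_\mu(w^p\one_{B_R^c})$ and $\beta:=\eta(0)$.
Since $\eta\le w$, \eqref{eq:pos} gives $\eta\le CR^{-2s}$ on $B_R$. It also gives $\eta/\beta\to1$ locally uniformly.

\emph{Claim: $\beta\ge cR^{-2s}$.}
Otherwise $\beta=o(R^{-2s})$, and so $\int_{B_{2R}\setminus B_{R/4}}w^p\to0$.
Take $x^*\in\partial B_R$ with $w(x^*)=LU(x^*)$.
Let $z$ maximize $h^{2s}w$ on $B_{R/2}(x^*)$, where $h(x):=R/2-|x-x^*|$. Then
\begin{equation}\label{eq:select}
h(z)^{2s}w(z)\ge c_1L\ge1,\qquad w\le4^sw(z)\ \text{ on }B_{h(z)/2}(z).
\end{equation}
Let $r:=\theta w(z)^{-1/(2s)}\le h(z)/2$, with $\theta>0$ small and fixed. We split $w(z)=G_\mu w^p(z)$ into three parts.
The ball $B_r(z)$ contributes at most $C\theta^{2N}w(z)^{1+N/s}\le w(z)/4$.
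The rest of $B_{2R}\setminus B_{R/4}$ contributes $o(r^{-2s})=o(w(z))$.
The remaining region contributes at most $CR^{-2s}\int_{B_R}w^p+C\beta$.
Since $\int_{B_R}w^p\to\mathsf c$, we get $w(z)\le C_1R^{-2s}$.
The constants $c_1,C_1$ do not depend on $L$, so this contradicts \eqref{eq:select} for large $L$. The claim follows.

Let $\phi:=(w-U)\one_{B_R}$ and $\Theta:=J+R^{-s}$. With $\cG=G_\mu$ in Lemma \ref{lem:red},
\[
(1-T)\phi=\cF+\eta\one_{B_R}-\one_{B_R^c}T\phi,\qquad \|\eta\one_{B_R}\|\le CR^{-\sigma}=o(\Theta).
\]
Part (a) and \eqref{eq:small} give $\|\phi-\Psi[K]\|=o(\Theta)$.
Now pair the equation with $VZ_0$. The left side gives zero, and the last term gives $O(\Theta R^{\sigma-n})$.
By part (b), \eqref{eq:k2} and \eqref{eq:sym},
\[
\cQ(K)+s\mathsf c^2\fm+s\mathsf c\beta=o(\Theta^2).
\]
Let $K'$ be the part of $K$ of degree at most $s/2$.
By \eqref{eq:R}, the quantities $|K-K'|^2$, $\fm$ and $J^2-|K|^2$ are $o(R^{-2s})$. Hence
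\[
\cQ(K')+s\mathsf c\beta=o(|K'|^2+R^{-2s}).
\]
This contradicts Proposition \ref{prop:plus} and the claim.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:3}]
For $n\le n_1(N)$, combine \cite[Theorem 1.1]{GKWa} with Theorem \ref{thm:1}(a).
In general, let $\Sigma^{(k)}$ be the $k$th derived set of the well-ordered set $\overline\Sigma\subset\R$.
Proposition \ref{prop:deficit} shows that
\[
\Sigma^{(1)}\subset(\Sigma\cup\{0\})+\{\cV_0,2\cV_0,\dots\}.
\]
The right side is a locally finite union of translates, so induction gives $\Sigma^{(k)}\subset[k\cV_0,\infty)$.
A compact well-ordered subset of $\R$ with empty $k$th derived set has type less than $\omega^k$. Thus $\Sigma$ has type at most $\omega^\omega$.

Let $n\le n_2(N)$. If $u_\infty\ne0$, then $\min u_i\ge c\int u_i^p$ is bounded below, and Theorem \ref{thm:2} excludes blow-up.
Hence $\Sigma^{(1)}\subset\{\cV_0,2\cV_0,\dots\}$ and $\Sigma^{(2)}=\emptyset$. The type is then at most $\omega^2$.
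\end{proof}

\appendix
\section{The moments of the Pohozaev form}\label{app:moments}
We prove Proposition \ref{prop:formula}.

\subsection{Reduction to one functional}
We use the following facts from \cite[Propositions 3.6, 3.9, 3.10, A.1 and A.2]{GKWa}. Let $z:=(1-|x|^2)/(1+|x|^2)$ and $\mathcal A:=\nabla^*\nabla+2$.
\begin{itemize}
\item $\cE(K)=\la\Pi h,\mathfrak p(\mathcal A)\Pi h\ra$, where $\mathfrak p$ is a negative multiple of the Hessian polynomial $p_{N,n}$.
\item In a block, $\Pi h$ is determined by a profile in $L^2((1-z^2)^{v+\ell-1}dz)$. The profiles of the elements $0,\dots,j$ span the same space as $(1+z)^{-\ell},\dots,(1+z)^{-\ell-j}$. In type $T$, the $j$th profile is $(1-z)^j(1+z)^{-\ell-j}$.
\item On profiles, $\mathcal A$ is the Gegenbauer operator with eigenvalues $\lambda_k=k(k+n-1)$, $k\ge\ell$. Dilation acts by $\frac12[\mathcal A,z]-vz$.
\item Between the modes $k$ and $k+1$, the tensor matrix element of $z$ is the scalar one times $c_{\varsigma,\ell}\beta_\varsigma(k+v)$. Here $c_{\varsigma,\ell}>0$ and $c_{T,\ell}=1$.
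\end{itemize}
By Rodrigues' formula, the coefficient of $(1+z)^{-\ell-j}$ on the $k$th orthonormal mode is
\[
\frac{(-1)^{k-\ell}2^v}{(k)_n}\left[(k+v-\tfrac12)\frac{\Gamma(k+\ell+n-1)}{(k-\ell)!}\right]^{1/2}
\cdot\frac{\Gamma(v-j)}{2^j\Gamma(\ell+j)}(k)_j(k+n-j)_j.
\]
The factor after the dot is an even polynomial in $k+v-\frac12$. It defines $f$ by linearity.
The scalar matrix element of $z$ is
\[
\frac12\left[\frac{(k+1-\ell)(k+\ell+n-1)}{(k+v-\frac12)(k+v+\frac12)}\right]^{1/2}.
\]
In $\cQ$, it is multiplied by $k\mathfrak p(\lambda_{k+1})-(k+n)\mathfrak p(\lambda_k)$ and by the two coefficients.
With $\theta_k:=\mathfrak p(\lambda_k)/(k)_n$, this gives
\[
\cQ(K)=2^{n-1}c_{\varsigma,\ell}\sum_{k\ge2}(\theta_k-\theta_{k+1})\,(\beta_\varsigma\pi_\ell f_-f_+)(k+v).
\]
The rearrangement has no boundary term, since the summands of $\cE$ are rational in $k$ and summable.
For a unit harmonic tensor $\sM$ of degree $m$, we have $f=\Gamma(v)/\Gamma(m)$ and $\cQ=m\cE$.
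It remains to prove, with $c>0$ independent of $m$, that
\begin{equation}\label{eq:goal}
\cE(\sM)=c\,m\,\Gamma(v+m)\Gamma(v-m)a_m.
\end{equation}

\subsection{Evaluation on harmonic tensors}
Put $\rho=-2e^{-2r}$ and $a=1+\rho/2$. The formula in \cite[proof of Proposition 3.1]{GKWa} says that $\mathfrak p(\lambda)$ is a positive multiple of
\[
[\rho^{N-1}]\,a^{n-2}J_\lambda\Bigl(\frac12f_N^2+\frac\rho sf_N\partial_\rho f_N\Bigr),\qquad
J_\lambda:=\frac\lambda{2(n-1)}+\int_0^\rho a^2(\partial_\rho\psi)^2d\rho.
\]
To the required order, $\psi=1+O(\rho)$ and $\varphi=e^{-sr}f_N$ solve the hyperbolic radial equations
\[
\psi_{rr}+n\coth r\,\psi_r=\lambda\psi/\sinh^2r,\qquad \varphi_{rr}+n\coth r\,\varphi_r=-s(n-s)\varphi.
\]
Let $\upsilon:=2\rho/a^2=-\sinh^{-2}r$. Clausen's identity shows that $\varphi^2$ is a multiple of
\[
|\upsilon|^s\,{}_3F_2(s,s-n+1,\tfrac12-N;1-N,1-2N;\upsilon)
\]
modulo relative order $\upsilon^N$. The coefficient above is a multiple of the residue of $|\upsilon|^{1-v}J_\lambda\,d(\varphi^2)$. Hence
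\begin{equation}\label{eq:extract}
\mathfrak p(\lambda)=c\sum_{j=0}^{N-1}\frac{(1-N)_j(1+N)_j\,j!}{(1-v)_j(1+v)_j(\frac32)_j}\,[\upsilon^j]J_\lambda,\qquad c>0.
\end{equation}

A harmonic polynomial in $x$ is its own harmonic extension to the hyperbolic half-space.
So, with $\chi:=\coth r$, the extension $\psi(\mathcal A)\sM$ has radial factor $(1-z^2)^{m/2}(\chi+z)^{-m}$.
Since $a^2(\partial_\rho\psi)^2d\rho=-(\partial_\chi\psi)^2d\chi$, we obtain
\[
\la\sM,J_{\mathcal A}\sM\ra=\frac{m(v-1)}{n-1}Y(1)+\frac{m^2}{2m+1}\bigl(Y(\chi)-Y(1)\bigr),\qquad
Y(\chi):=\int_{-1}^1\frac{(1-z^2)^{m+v-1}}{(\chi+z)^{2m+1}}dz.
\]
With $t=v-m$, we have $Y(1)=2^{n-2}\Gamma(v+m)\Gamma(t-1)/\Gamma(n-1)$.
Euler's integral and the quadratic and Pfaff transformations give
\[
Y(\chi)=Y(1)\,{}_2F_1(m+\tfrac12,1-v;2-t;\upsilon)
\]
through order $N-1<t-1$ in $\upsilon=1-\chi^2$.
Substitution in \eqref{eq:extract} proves \eqref{eq:goal} with
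\[
a_m=\frac{1+\frac{m(n-1)}{t-1}S_m}{(2m+1)(v^2-N^2)},\qquad
S_m:=\sum_{j=0}^{N-1}\tau_{m,j},\qquad
\tau_{m,j}:=\frac{(1-N)_j(1+N)_j(m+\frac12)_j}{(1+v)_j(\frac32)_j(2-t)_j}.
\]
This sequence satisfies \eqref{eq:rec} for $m=0$. For $m\ge1$, \eqref{eq:rec} is equivalent to
\[
\frac{(2m-1)(t^2-N^2)}{t-1}S_m-(m-1)(2t+1)S_{m-1}=v.
\]
The $j$th summand on the left equals $C_j-C_{j+1}$, where $C_j:=(v+j)(2j+1)\tau_{m-1,j}$.
Since $C_0=v$ and $C_N=0$, the proof is complete. \qed

\section{Metrics with the largest order type}\label{app:examples}
Let $n>n_1(N)$. Take $\tau:=s/2$ if $n>n_2(N)$, and $\tau:=s-\frac14$ otherwise.
In both cases $\cQ$ takes a negative value on $E_\tau$.
In the first case this is Proposition \ref{prop:minus}.
In the second, the tensor block $\ell=2$ is indefinite by the reduced-energy computations of \cite{BM,WZ,GKW25} for $N=1,2,3$, and by \cite[Theorem 6.8]{GKWb} for $N\ge4$.

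\subsection{A nondegenerate critical point}
Choose $W$ diagonal, with $W_{ijij}=w_{i-j}$ and indices taken modulo $n-1$, where $w_k=w_{-k}$ and $\sum_{k\ne0}w_k=0$.
Then every element of $E_\tau$ is invariant under coordinate sign changes and cyclic permutations of $x'$.
The next argument adapts the selection of a point on the null cone in \cite{GKWb}.

\begin{lemma}\label{lem:seed}
There is $K\in E_\tau$ for which $(0,1)$ is a nondegenerate critical point of $\cE_K$.
\end{lemma}
\begin{proof}
By symmetry, $(0,1)$ is critical whenever $\cQ(K)=0$, and the Hessian there is diagonal.
Its entries are multiples of the three quadratic forms $(\lambda\partial_\lambda)^2\cE_K$, $\Delta_{a'}\cE_K$ and $\partial_{a_n}^2\cE_K$ at $(0,1)$.

None of these is a multiple of $\cQ$.
The first equals $4d\,\cQ$ in degree $d$.
The other two vanish at $\sW$ by Lemma \ref{lem:E}, whereas $\cQ(\sW)>0$.
They are nonzero, since their polarizations at $(\sW,|x'|^2\sW)$ and $(\sW,x_n^2\sW)$ are $(2n+6)\cE(\sW)$ and $2\cE(\sW)$.

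The form $\cQ$ is positive on the two-dimensional subspace of degree four and takes a negative value. So it is indefinite of rank at least three.
Its real null cone is therefore Zariski dense in an irreducible quadric. The product of the three forms cannot vanish on the whole cone.
\end{proof}

\subsection{Bubbles at prescribed sites}
On the round $\mathbb{RP}^n$, the Green function is the sum of the spherical one and its antipodal image.
Thus \eqref{eq:G} holds and $A(0,0)>0$ at every point.
By \eqref{eq:param}, these properties persist under small smooth perturbations.
Choose a conformal representative that is Euclidean on a coordinate ball $B_3$.

Write the tensor of Lemma \ref{lem:seed} as $K=K'+K''$, where $K'$ is its part of degree $\tau$, possibly zero. For $j\ge2$, put
\[
\xi_j:=e_n/j,\qquad \varrho_j:=1/(8j^2),\qquad \mu_j:=e^{-j},\qquad \vep_j:=c_0\mu_j^\tau.
\]
Let $\chi\in C_c^\infty(B_2)$ equal one on $B_1$. On $B_3$, replace the metric by $g=\exp H$, where
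\[
H:=c_0\chi K'+\sum_j\vep_j\,\chi\Bigl(\frac{x-\xi_j}{\varrho_j}\Bigr)K''\Bigl(\frac{x-\xi_j}{\mu_j}\Bigr).
\]
The series converges in $C^\infty$ because $\deg K''<\tau$.
For small $c_0>0$, the metric satisfies \eqref{eq:G} and \eqref{eq:M}.
Since $K'$ is independent of $x_n$, we have $H=\vep_jK((x-\xi_j)/\mu_j)$ near $\xi_j$. In particular, $x-\xi_j$ is a normal chart.

Let $\cI$ be a finite set of indices, $m:=\min\cI$, and $\delta:=\mu_m^\tau$.
Define $R_j$ by $R_j^{-2s}=\delta\mu_j^s$, and write $\bB_j:=\bB_{\xi_j,\mu_j}$.
If $\tau=s/2$, we call every $\cI$ admissible. Otherwise we require $\max\cI\le(1+\theta_0)m$, with $\theta_0>0$ small and fixed.
In both cases, uniformly for admissible $\cI$ and $j\in\cI$,
\begin{equation}\label{eq:adm}
R_j^{-s}=o(\vep_j),\qquad \mu_jR_j=o(\varrho_j),\qquad \sum_{l\ge m}\mu_l^s\varrho_l^{-2s}=o(\delta)\qquad(m\to\infty).
\end{equation}

\begin{proposition}\label{prop:glue}
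For all large $m$ and all admissible $\cI$, there is $u\in\cS$ such that
\begin{equation}\label{eq:type}
u\le C\Bigl(\delta+\sum_{j\in\cI}\bB_j\Bigr),\qquad u(\xi_j)\ge C^{-1}\mu_j^{-s}\quad(j\in\cI).
\end{equation}
The constant $C$ is independent of $\cI$.
\end{proposition}
\begin{proof}
The unknowns are $u\in C(M)$ and, for each $j\in\cI$, a pair $(\theta_j,\psi_j)$.
Here $\theta_j=(a_j,\lambda_j)$ lies in a small fixed closed ball about $(0,1)$, and $\psi_j\in X$ satisfies $\|\psi_j\|\le\vep_j$. Put
\[
K_j:=\vep_jK(a_j+\lambda_j\,\cdot),\qquad \phi_j:=\Psi[K_j]+\psi_j,\qquad D_j:=\xi_j+\mu_j(a_j+\lambda_jB_{R_j}).
\]
Define $\tilde u$ on $D_j$ as the rescaling of $\min\{(U+\phi_j)_+,LU\}$, and elsewhere as $\min\{u_+,L\delta\}$.
Let $u^*:=G\tilde u^p$, and let $w_j^*$ be its rescaling from $D_j$ to $B_{R_j}$.

Fix $L$ and let $m$ be large. Since $\phi_j\to0$ locally uniformly, $D_j$ contributes at most $C\bB_j$ to $u^*$, with $C$ independent of $L$.
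The complement of the balls contributes at most $C(L\delta)^p\le\delta$. By \eqref{eq:adm},
\begin{equation}\label{eq:clamp}
0<u^*\le C\delta\ \text{ off }\textstyle\bigcup D_j,\qquad 0<w_j^*\le CU\ \text{ on }B_{R_j}.
\end{equation}
We take $L>C$. The contribution of $M\setminus D_j$ to $w_j^*$ is $O(R_j^{-2s})$.
It has norm $o(\vep_j)$, and its pairing with $VZ_\alpha$ is $o(\vep_j^2)$.

Set $\cF_j:=\one_{B_{R_j}}(w_j^*-U-T\phi_j)$.
Let $S$ be the projection of $X$ onto the range of $1-T$ along the $Z_\alpha$, followed by the inverse normalized by \eqref{eq:orth}.
Let $\mathsf H$ be half the Hessian of $\cE_K$ at $(0,1)$. Consider the map
\[
u\mapsto u^*,\qquad \psi_j\mapsto S\cF_j-\Psi[K_j],\qquad
\theta_j\mapsto\theta_j-\vep_j^{-2}\,\mathsf H^{-1}\Bigl(\int VZ_\alpha\cF_j\Bigr)_\alpha.
\]
Apply Lemma \ref{lem:kernel} at $\xi_j$ with $\Theta=\vep_j$, and then make the affine change of variables given by $\theta_j$.
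By Lemma \ref{lem:red}(a), the new $\psi_j$ has norm at most $\epsilon_m\vep_j$, where $\epsilon_m\to0$. We restrict $\psi_j$ to this smaller ball.

In Lemma \ref{lem:red}(b), we now have $\fm=O(\mu_j^{2s})$. By \eqref{eq:solv}, the linear term is $O(\vep_jR_j^{s-n})$. Therefore
\[
\vep_j^{-2}\Bigl(\int VZ_\alpha\cF_j\Bigr)_\alpha=\tfrac12\lambda_j\nabla\cE_K(\theta_j)+o(1),
\]
and the new $\theta_j$ stays in its ball.
The map is continuous and has relatively compact image, since $G$ and $T$ are compact and $\tilde u$ is bounded.
Schauder's theorem gives a fixed point.

At this point $(1-T)\phi_j=\cF_j$, so $U+\phi_j=w_j^*$ on $B_{R_j}$.
By \eqref{eq:clamp}, the truncations are inactive. Thus $u=\tilde u=Gu^p$, and \eqref{eq:type} holds.
\end{proof}

\begin{proof}[Proof of sharpness in Theorems \ref{thm:2} and \ref{thm:3}]
Let $\cS_\cI$ be the set of solutions satisfying \eqref{eq:type}.
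Fix $k$, take $\cI=\{m,\dots,m+k-1\}$, and let $m\to\infty$.
By \eqref{eq:type}, the solutions in $\cS_\cI$ have bounded volume, zero weak limit and exactly $k$ bubbles.
Proposition \ref{prop:deficit} gives $k\cV_0\in\Sigma^{(1)}$. Since $k$ is arbitrary, $\Sigma$ has type at least $\omega^2$.

Now let $n>n_2(N)$ and fix a large $m$. Then $\cS_\cI\ne\emptyset$ for every finite $\cI$ with minimum $m$.
Let $u_i\in\cS_{\cI\cup\{i\}}$ and $i\to\infty$.
By \eqref{eq:type}, exactly one bubble splits off, and the weak limit $u$ of a subsequence lies in $\cS_\cI$.
In particular, $\min u_i\ge c\int u_i^p$ stays bounded below while $\max u_i\to\infty$. This completes the proof of Theorem \ref{thm:2}.

Finally, we show by induction on $k$ that each such $\cS_\cI$ contains a solution $u$ with $\cV(u)+k\cV_0\in\Sigma^{(k)}$.
This is clear for $k=0$.
Given the assertion for $k$, choose $u_i\in\cS_{\cI\cup\{i\}}$ accordingly.
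By Proposition \ref{prop:deficit}, along a subsequence the numbers $\cV(u_i)+k\cV_0$ converge strictly from below to $\cV(u)+(k+1)\cV_0$, with $u\in\cS_\cI$.
This limit belongs to $\Sigma^{(k+1)}$.
All derived sets are therefore nonempty, so $\Sigma$ has type at least $\omega^k$ for every $k$. Its type is $\omega^\omega$.
\end{proof}

\end{document}
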